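\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsthm,amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\begin{document}

\subjclass[2020]{35B44 (primary), 35Q55, 60H50, 37K10}
\keywords{Calogero--Moser derivative nonlinear Schr\"odinger equation, instability of blow-up, regularization by noise, Lax pair, embedded eigenvalue}

\title[Noise prevents blow-up for CM--DNLS]{Arbitrarily weak noise prevents blow-up for Calogero--Moser derivative nonlinear Schr\"odinger equation}
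\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Calogero--Moser derivative nonlinear Schr\"odinger equation (CM-DNLS) is $L^2$-critical and completely integrable, and it has smooth solutions that blow up in finite time.

In this paper, we show that a single Brownian motion removes this blow-up. We add to the equation an arbitrarily small analytic potential whose center performs a Brownian motion of arbitrarily small amplitude. Then \emph{every} smooth initial datum, of any mass and with no symmetry or chirality, gives a solution that is \emph{almost surely global}. Equivalently, a Stratonovich transport noise regularizes the equation with a static potential. The noise is needed: we also prove that smooth blow-up occurs for every static potential.

The potential destroys the conservation of the Lax hierarchy. We replace it by an \emph{operator Newton equation}, which stays regular up to the blow-up time and turns blow-up into the appearance of an eigenvalue. We then show that the noise acts transversally on this eigenvalue, whatever the blow-up rate and the number of bubbles.
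\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{eq:main}
\begin{cases}
i\partial_tu+\partial_{xx}u+2D_+(|u|^2)u=W(t,x)u,\qquad x\in\R,\\
u(0)=u_0,
\end{cases}
\end{equation}
where $D=-i\partial_x$, $D_+=D\Pi$, the operator $\Pi$ projects onto positive frequencies, and $W$ is a real potential. The flow conserves the mass $M(u)=\int|u|^2dx$. For $W=0$, this is the Calogero--Moser derivative nonlinear Schr\"odinger equation (CM-DNLS), obtained in \cite{ABW} as a continuum limit of the Calogero--Moser particle system. It is $L^2$-critical, it has a Lax pair, and its ground state $\sqrt2/(x+i)$ has mass $2\pi$.

Let us recall what is known for $W=0$. Local well-posedness in $H^s$, $s>\frac12$, is due to de Moura and Pilod \cite{MP}. For chiral data, that is, $u_0=\Pi u_0$, G\'erard and Lenzmann \cite{GL} proved global existence in the energy space up to mass $2\pi$. Killip, Laurens, and Vi\c{s}an \cite{KLV} reached $L^2$ below this mass by means of an explicit formula. Above $2\pi$ there are smooth blow-up solutions. The first were found by K.~Kim, T.~Kim, and Kwon \cite{KKK}. Jeong and T.~Kim \cite{JK} then constructed, for each $L\ge1$, solutions in $H^\infty=\bigcap_mH^m(\R)$ that concentrate at the scale $(T-t)^{2L}$, with mass arbitrarily close to $2\pi$. Every finite energy blow-up solution resolves into finitely many ground states \cite{KK}. In the smooth single-bubble case, the scale is either quantized or smaller than any power of $T-t$ \cite{JKKK}. On the torus, Chen and Lenzmann \cite{CL} classified the blow-up of finite-gap data and gave explicit unstable examples. They also announced explicit examples on the line.

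The constructions in \cite{KKK,JK} require tuning unstable parameters. The formal modulation laws in those papers predict a \emph{rotational instability}: a generic nearby solution should concentrate, turn its phase quickly, and spread out again. One would like to know whether \emph{any} singularity of (CM-DNLS), near these examples or far from them, survives a small disturbance. We prove that none survives a small random one.

Let $V$ be a real function such that
\begin{equation}\label{eq:V}
e^{a|\xi|}\widehat V\in L^2(\R)\ \text{ for some }a>0,\qquad \widehat V\neq0\ \text{ almost everywhere}.
\end{equation}
Examples are $\eps e^{-x^2}$, $\eps\,\mathrm{sech}^2x$, and $\eps(1+x^2)^{-1}$, for any $\eps\ne0$. Let $\beta_t$ be a standard real Brownian motion.

\begin{thm}[Noise prevents blow-up]\label{thm:main}
Let $V$ satisfy \eqref{eq:V} and let $\kappa\neq0$. For every $u_0\in H^\infty$, the solution to \eqref{eq:main} with
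\[
W(t,x)=V(x+\kappa\beta_t)
\]
is almost surely global, that is, $u\in C([0,\infty);H^\infty)$.
\end{thm}

By It\^o's formula, $\tilde u(t,x)=u(t,x-\kappa\beta_t)$ solves the Stratonovich equation
\begin{equation}\label{eq:spde}
i\,d\tilde u+\big(\partial_{xx}\tilde u+2D_+(|\tilde u|^2)\tilde u-V(x)\tilde u\big)dt+i\kappa\,\partial_x\tilde u\circ d\beta_t=0.
\end{equation}
Thus \eqref{eq:spde} has global smooth solutions for each $\kappa\ne0$. This is false for $\kappa=0$.

\begin{thm}[Blow-up without noise]\label{thm:blowup}
Let $V\in H^\infty$ be real and let $\eps>0$. There is $u_0\in H^\infty$ with $M(u_0)<2\pi+\eps$ such that the solution to \eqref{eq:main} with $W=V(x)$ blows up in finite time.
\end{thm}

\subsection*{Comments on Theorem \ref{thm:main}}
\

\emph{1. Method and novelties.}
We use no modulation analysis, soliton resolution, or explicit formula. Instead, we transport the position operator and the Lax operator by the unitary flow of the Lax pair. The resulting operators satisfy
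\begin{equation}\label{eq:intro newton}
\dot X=2P,\qquad \dot P=-W'(t,X),\qquad [X,P]=i\big(I-\tfrac1{2\pi}u_0u_0^*\big),
\end{equation}
where a dot denotes $\partial_t$ and a prime denotes $\partial_x$. This is an infinite-dimensional form of the matrix model for Calogero--Moser particles \cite{KKS,Po}. For $W=0$, the formula $X(t)=X(0)+2tP(0)$ underlies the explicit formula of \cite{KLV}. For the unperturbed chiral equation on the torus, a spectral criterion for blow-up and a virial identity like the one in Lemma~\ref{lem:eigen} appear in \cite{CL}; see also \cite{GP}. Our main new ingredient is the transversality in Proposition~\ref{prop:transversal}, which holds at every smooth singularity.

\emph{2. Instability of blow-up.}
The theorem applies to all the data of \cite{KKK,JK} in $H^\infty$. It applies equally to data that blow up with several bubbles or at a super-polynomial rate. It also has a deterministic consequence. The lifespan is lower semicontinuous in the path, and Wiener measure has full support. Hence, for each $u_0$, the continuous paths $\omega$ with $\omega(0)=0$ for which $W=V(x+\omega(t))$ gives a global solution form a dense $G_\delta$ set.

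\emph{3. Regularization by noise.}
For the usual supercritical NLS, a spatially smooth conservative noise makes regular localized data blow up with positive probability \cite{dBD}. Results in the opposite direction use a large perturbation. Strong non-conservative noise prevents blow-up with high probability \cite{BRZ,SZZ}, and transport noise in a suitable scaling limit delays it for some dissipative equations \cite{FGL}. The one-dimensional quintic NLS is almost surely global if the whole dispersion is multiplied by white noise \cite{DT}. In Theorem~\ref{thm:main}, the perturbation conserves mass, its size is arbitrarily small and independent of $u_0$, and the probability is one. The closest results that we know are finite-dimensional: noise prevents the collapse of point vortices \cite{FGP} and of point charges \cite{DFV}.

\emph{4. Assumptions on the noise.}
Some potential is needed in \eqref{eq:spde}, since for $V=0$ the noise only translates the solution. We use two properties of the path $\kappa\beta$. It is almost surely not Lipschitz on any interval, and its law is quasi-invariant under shifts by $C_c^\infty((0,\infty))$. The theorem holds for any random continuous path with these properties.

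\emph{5. What is not proved.}
The exceptional event is allowed to depend on $u_0$. We obtain no quantitative bound on the Sobolev norms and no long-time asymptotics. We do not treat multiplicative noise $V(x)u\circ d\beta_t$, for which the force in \eqref{eq:intro newton} would not be a bounded function of time.

\subsection*{Strategy of the proof}
Fix $u_0$, and let $T(\omega)$ be the lifespan for $W=V(x+\omega(t))$. The operators $X(t)$ and $P(t)$ have limits as $t\uparrow T(\omega)$, and they depend differentiably on $\omega$ uniformly up to that time. The spectral measure of $X(t)$ in the state $u_0$ is $|u(t)|^2dx$. So if $T=T(\omega)<\infty$, then $X(T)$ has an eigenvalue $x_0$, with an eigenvector $\psi$ that carries mass $2\pi$.

We construct a functional $\ell$ that plays the role of a generalized eigenfunction at $x_0$, distinct from $\psi$. If $X(T)$ is perturbed in a direction $A$, the eigenvalue can persist only if $\ell(A\psi)=0$. This is the mechanism of the Fermi golden rule for embedded eigenvalues; compare \cite{AHS}. It imposes \emph{two} real conditions, while only one parameter, the blow-up time, is free to adjust. We deduce that, for suitable $h=(h_1,h_2)$ and all small $p\in\R^2$,
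\[
|T(\omega+p\cdot h)-T(\omega)|\gtrsim|p|.
\]
A real function cannot satisfy such an inequality at all points of a planar set of positive measure. The Cameron--Martin theorem then gives Theorem~\ref{thm:main}.

The main difficulty is to show that variations of the path move $\ell(A\psi)$ in two independent directions. We have no expansion of the solution near the singularity, so we argue by duality. If transversality fails, an adjoint solution $y$ is orthogonal to the direction of the noise. The roughness of $\omega$ produces infinitely many further orthogonality relations, as in pathwise versions of Norris' lemma \cite{HP}. Together with unique continuation, they force $y$ to be a multiple of $u$. We exclude this by testing $y$ against variations built from the resolvent of the Lax operator, which stay regular up to the blow-up time.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} contains the Lax identities, the Newton equation, and the Cauchy theory. Section~\ref{sec:spectral} describes the operators at the blow-up time and linearizes their flow. In Section~\ref{sec:proofs}, we prove Theorem~\ref{thm:blowup} and reduce Theorem~\ref{thm:main} to Proposition~\ref{prop:transversal}. That proposition is proved in Section~\ref{sec:transversal}.

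\section{Notation and preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the $L^2$ norm, $\ip fg=\int f\ol g\,dx$, $\widehat f(\xi)=\int e^{-ix\xi}f\,dx$, and $fg^*$ for the operator $\varphi\mapsto\ip\varphi gf$. The bounded operators from $H^m$ to $H^n$ form the space $\mathcal L(H^m,H^n)$. Integrals of operators are taken in the strong sense. A \emph{potential} is a real function $W\in C([0,\infty);H^\infty)$. Everything in this section has an obvious version backward in time. We set
\[
\calD=\{f\in H^\infty:xf\in H^\infty\},\qquad \fm_\delta(u)=\sup_{y\in\R}\int_y^{y+\delta}|u|^2dx.
\]
For $a,b,u\in H^\infty$, define the operators
\[
\Gamma(a,b)f=a\Pi(\ol bf),\qquad L_u=D-\Gamma(u,u),\qquad H_uf=D^2f-2uD_+(\ol uf).
\]
Then $\Gamma(a,b)^*=\Gamma(b,a)$, and \eqref{eq:main} reads $\dot u=\calF(u):=-i(H_u+W)u$. Real differentials in $u$ are denoted by $d$. For example, $dL_u[\eta]=-\Gamma(\eta,u)-\Gamma(u,\eta)$.

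\subsection{The Lax pair}
For $W=0$, the identity \eqref{eq:lax} below is the Lax equation of \cite{GL,KKK}.

\begin{lem}[Algebraic identities]
We have, with \eqref{eq:x} understood on $\calD$,
\begin{gather}
i[H_u,x]=2L_u,\qquad i[\Gamma(a,b),x]=\tfrac1{2\pi}ab^*,\label{eq:x}\\
[e^{i\tau x},\Gamma(a,b)]=-\frac1{2\pi}\int_0^\tau(e^{i\sigma x}a)(e^{i(\sigma-\tau)x}b)^*d\sigma,\label{eq:exp}\\
[L_u,\Gamma(a,b)]=\Gamma(L_ua,b)-\Gamma(a,L_ub)+\Gamma(a\Pi(\ol bu),u)-\Gamma(u,b\Pi(\ol au)),\label{eq:LGamma}\\
dL_u[\calF(u)]+i[H_u+W,L_u]=-W'.\label{eq:lax}
\end{gather}
\end{lem}
\begin{proof}
On the Fourier side, one reads off $[x,D_+]=i\Pi$, $[x,\Pi]f=\frac i{2\pi}\int f$, and $[e^{i\tau x},\Pi]=-\mathbf 1_{(0,\tau)}(D)e^{i\tau x}$ for $\tau>0$, with the analogous formula for $\tau<0$. These give \eqref{eq:x} and \eqref{eq:exp}.

For a multiplier $f$, we have $\Pi f\Pi=f_+\Pi+\Pi f_-$, where $f_+=\Pi(f)$ and $f_-=f-f_+=\ol{\Pi(\ol f)}$. Hence
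\[
\Gamma(a,b)\Gamma(c,d)=\Gamma(a\Pi(\ol bc),d)+\Gamma(a,d\Pi(\ol cb)).
\]
Together with $[D,\Gamma(a,b)]=\Gamma(Da,b)-\Gamma(a,Db)$, this yields \eqref{eq:LGamma}, and also
$H_u=L_u^2+\Gamma(L_uu,u)+\Gamma(u,L_uu)$. Then \eqref{eq:LGamma} gives $[L_u,H_u]=\Gamma(H_uu,u)-\Gamma(u,H_uu)$, which is \eqref{eq:lax} for $W=0$. The remaining terms follow from
\begin{equation}\label{eq:phase}
dL_u[ifu]=i[f,L_u]+f'\qquad(f\text{ real}),
\end{equation}
applied with $f=-W$.
\end{proof}

Let $u\in C([0,T);H^\infty)$ solve \eqref{eq:main}. It satisfies $\partial_t|u|^2=-2\partial_x\Re(\ol uL_uu)$, so for smooth bounded $a$,
\begin{equation}\label{eq:cont}
\Big|\frac d{dt}\int a|u|^2dx\Big|\le2\|a'\|_{L^\infty}\|u\|\|L_uu\|.
\end{equation}
The operator $H_{u(t)}+W(t)$ is a symmetric first-order perturbation of $D^2$, and its commutator with $D^m$ has order $m$. By the usual energy estimates, it generates a unitary propagator,
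\[
\dot U=-i(H_u+W)U,\qquad U(0)=I,
\]
which is an automorphism of each $H^m$ for $t<T$. By \eqref{eq:x}, it is also an automorphism of $\calD$. Note that $u(t)=U(t)u_0$.

We use the adapted norms $\|f\|_{m,u}=\sum_{j\le m}\|L_u^jf\|$. For fixed $u\in H^\infty$, this norm is equivalent to the $H^m$ norm.

\begin{lem}[Estimates for the hierarchy]\label{lem:hierarchy}\
\begin{enumerate}
\item We have $\|e^{i\tau x}f\|_{m,u}\lesssim\langle\tau\rangle^m\|f\|_{m,u}$ and $\|af\|_{m,u}\lesssim\|a\|_{H^{m+1}}\|f\|_{m,u}$. The constants depend only on $m$ and, if $m\ge1$, on $\|u\|_{m-1,u}$.
\item If $u$ solves \eqref{eq:main} on $[0,T)$ with $T<\infty$, then $\|U(t)\varphi\|_{m,u(t)}\sim\|\varphi\|_{m,u_0}$. The constants depend only on $m$, on $\|u_0\|_{m,u_0}$, and on upper bounds for $T$ and the Sobolev norms of $W$.
\item There is a universal $\eps_0>0$ such that $\fm_\delta(u)\le\eps_0$ implies $\|u\|_{H^m}\le C(m,\delta,\|u\|_{m,u})$.
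\end{enumerate}
\end{lem}
\begin{proof}
(1) By \eqref{eq:exp},
\begin{equation}\label{eq:weyl0}
L_ue^{i\tau x}=e^{i\tau x}(L_u+\tau)-\frac1{2\pi}\int_0^\tau(e^{i\sigma x}u)(e^{i(\sigma-\tau)x}u)^*d\sigma.
\end{equation}
The first bound follows by induction on $m$, and the second by Fourier inversion.

(2) For $f=U(t)\varphi$, \eqref{eq:lax} gives
\[
(\partial_t+i(H_u+W))L_u^mf=-\sum_{j<m}L_u^jW'L_u^{m-1-j}f.
\]
By (1), the right-hand side is $O(\|f\|_{m-1,u})$ in $L^2$. We conclude by induction on $m$, integrating in both time directions and including the case $f=u$ at each step.

(3) Sum the Gagliardo--Nirenberg inequality over intervals of length $\delta$ to get
\[
\|u\Pi(|u|^2)\|\lesssim\|u\|_{L^6}^3\lesssim\fm_\delta(u)\big(\|u'\|+\delta^{-1}\|u\|\big).
\]
Since $Du=L_uu+u\Pi(|u|^2)$, this bounds $\|u\|_{H^1}$ if $\eps_0$ is small. The higher norms follow inductively from $\|Df\|_{H^j}\lesssim\|L_uf\|_{H^j}+\|u\|_{H^{\max(j,1)}}^2\|f\|_{H^j}$.
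\end{proof}

\subsection{The operator Newton equation}
For a solution on $[0,T)$, we put
\[
X(t)=U(t)^*xU(t),\qquad P(t)=U(t)^*L_{u(t)}U(t),\qquad v=u_0.
\]
Thus $\ip{a(X(t))v}v=\int a|u(t)|^2dx$.

\begin{lem}[Regularity up to the final time]\label{lem:newton}
Let $T<\infty$. There are self-adjoint operators $X(T)$ and $P(T)$ such that the following hold uniformly for $t\in[0,T]$.
\begin{enumerate}
\item On $\calD$ and on $H^1$, respectively,
\[
X(t)=x+2\int_0^tP(s)\,ds,\qquad P(t)=L_{u_0}-\int_0^tW'(s,X(s))\,ds.
\]
\item The domain of $P(t)^m$ is $H^m$, with $\sum_{j\le m}\|P(t)^j\varphi\|\sim\|\varphi\|_{H^m}$. On $H^m$, the operator $e^{i\tau X(t)}$ has norm $O(\langle\tau\rangle^m)$ and is strongly continuous in $(t,\tau)$.
\item $\calD=\{\varphi\in H^\infty\cap\mathrm{Dom}\,X(t):X(t)\varphi\in H^\infty\}$. In particular, $e^{i\tau X(t)}\calD=\calD$.
\item With $X=X(t)$, $P=P(t)$, and $v_\sigma=e^{i\sigma X}v$,
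\begin{equation}\label{eq:weyl}
Pe^{i\tau X}=e^{i\tau X}(P+\tau)-\frac1{2\pi}\int_0^\tau v_\sigma v_{\sigma-\tau}^*\,d\sigma.
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
For $t<T$, these follow from \eqref{eq:x}, \eqref{eq:lax}, Lemma~\ref{lem:hierarchy}, and \eqref{eq:weyl0}. If $X_1,X_2$ are two operators that satisfy (2) and (3), then differentiation in $\sigma$ gives, on $\calD$,
\begin{equation}\label{eq:duhamel}
e^{i\tau X_1}-e^{i\tau X_2}=i\int_0^\tau e^{i\sigma X_1}(X_1-X_2)e^{i(\tau-\sigma)X_2}d\sigma.
\end{equation}
By (1), the map $t\mapsto e^{i\tau X(t)}$ is therefore Lipschitz in $\mathcal L(H^{m+1},H^m)$, locally uniformly in $\tau$. Its limit as $t\uparrow T$ is a strongly continuous unitary group, and we let $X(T)$ be the generator. We define $P(T)$ by the formula in (1). It differs from $D$ by a symmetric operator that is bounded on each $H^m$. Now (1), (2), and (4) pass to the limit, and so does the inclusion $\subset$ in (3).

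Conversely, let $\varphi$ and $X(T)\varphi$ lie in $H^\infty$. Testing (1) against $\calD$ shows that $x\varphi=X(T)\varphi-2\int_0^TP(s)\varphi\,ds\in H^\infty$.
\end{proof}

For $a\in H^\infty$, the differential of $X\mapsto a(X)$ is
\[
da(X)[A]=\frac i{2\pi}\int_\R\widehat a(\tau)\int_0^\tau e^{i\sigma X}Ae^{i(\tau-\sigma)X}d\sigma\,d\tau.
\]
By Lemma~\ref{lem:newton}(2), this is a bounded map on each space $\mathcal L(H^m,H^n)$. Applying \eqref{eq:duhamel} once or twice, we see that for $\Delta=X_1-X_2$,
\begin{equation}\label{eq:taylor}
a(X_1)-a(X_2)=O(\|\Delta\|),\qquad a(X_1)-a(X_2)=da(X_2)[\Delta]+O(\|\Delta\|^2),
\end{equation}
where all norms are taken in $\mathcal L(H^m,H^m)$.

Now take two solutions on $[0,T)$ with the same initial datum and with potentials $W_1,W_2$. By Lemma~\ref{lem:newton}(1), $\Delta=X_1-X_2$ is bounded on $H^m$, and
\begin{equation}\label{eq:difference}
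\ddot\Delta=-2\big(W_1'(X_1)-W_2'(X_2)\big),\qquad\Delta(0)=\dot\Delta(0)=0.
\end{equation}
Gronwall's inequality and \eqref{eq:taylor} give
\begin{equation}\label{eq:stability}
\sup_{[0,T]}\|X_1-X_2\|_{\mathcal L(H^m,H^m)}\lesssim\sup_{[0,T]}\|W_1-W_2\|_{H^{m+2}}.
\end{equation}

\subsection{The Cauchy problem}
For $W=0$, the local theory of \cite{MP} provides $H^\infty$ solutions that continue as long as their Sobolev norms stay bounded. We deduce the general case from this.

\begin{prop}\label{prop:cauchy}
For each $u_0\in H^\infty$ and each potential $W$, \eqref{eq:main} has a unique maximal solution $u\in C([0,T);H^\infty)$. Moreover:
\begin{enumerate}
\item If $T<\infty$ and $\delta>0$, then $\fm_\delta(u(t))>\eps_0$ for $t$ close to $T$. In particular, $\|u(t)\|_{H^1}\to\infty$.
\item Let $u_0^n\to u_0$ in $H^\infty$, let $W_n\to W$ in $C_{\rm loc}([0,\infty);H^\infty)$, and let $t_1<T$. Then the corresponding solutions exist on $[0,t_1]$ for large $n$, and they converge to $u$ in $C([0,t_1];H^\infty)$.
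\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{eq:stability}, two solutions have the same $X(t)$, hence the same $|u(t)|^2$. They then solve the same linear Schr\"odinger equation with a bounded complex potential, so they coincide.

For existence, let $u^n$ follow (CM-DNLS) between the times $j/n$. At time $(j+1)/n$, multiply it by $e^{-i\vartheta_j}$, where $\vartheta_j=\int_{j/n}^{(j+1)/n}W\,dt$. Between these times, $\|L_u^mu\|$ is conserved. A multiplication changes it to $\|(L_u-\vartheta_j')^mu\|$, which by Lemma~\ref{lem:hierarchy}(1) is at most $\|L_u^mu\|+C(\|u\|_{m-1,u})/n$. By induction on $m$, all the norms $\|u^n\|_{m,u^n}$ are bounded for $t\le1$, uniformly in $n$. The multiplications do not change $|u^n|$, so \eqref{eq:cont} gives
\begin{equation}\label{eq:local mass}
\fm_\delta(u^n(t))\le3\fm_\delta(u^n(s))+C\delta^{-1}|t-s|.
\end{equation}
Choose $\delta$ with $\fm_\delta(u_0)\le\eps_0/6$. Then $\fm_\delta(u^n)\le\eps_0$ on an interval $[0,t_0]$, where $t_0$ depends only on $\delta$, $\|u_0\|_{1,u_0}$, and the Sobolev norms of $W$. By Lemma~\ref{lem:hierarchy}(3), the $u^n$ exist on $[0,t_0]$ and are bounded in every $H^m$. They satisfy the integral form of \eqref{eq:main} up to an error $O(1/n)$. A subsequence converges weakly in $H^m$ and locally uniformly, and its limit is a solution.

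If (1) failed, $u$ would be bounded in $H^1$ along a sequence of times tending to $T$, by Lemma~\ref{lem:hierarchy}. The existence time just obtained would then extend $u$ beyond $T$.

For (2), denote the solutions by $u^n$, and choose $\delta$ with $\fm_\delta(u)\le\eps_0/8$ on $[0,t_1]$. Suppose that $u^n(s)\to u(s)$ in $L^2$. By Lemma~\ref{lem:hierarchy} and \eqref{eq:local mass}, the $u^n$ with $n$ large exist and are bounded in $H^\infty$ on $[s,s+t_0]$, with $t_0$ independent of $s$. By uniqueness, they converge weakly to $u$ there. Mass conservation and interpolation make the convergence strong. Finitely many such steps cover $[0,t_1]$.
\end{proof}

\section{Spectral description of blow-up}\label{sec:spectral}

In this section, $u$ is a maximal solution with $T<\infty$, and $W$ is any potential. Unless a time is indicated, we write $X=X(T)$, $P=P(T)$, $v_\tau=e^{i\tau X}v$, and $R(k)=(P-k)^{-1}$.

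\subsection{Eigenvectors}

\begin{lem}\label{lem:eigen}
The operator $X$ has at least one and at most $M(u_0)/2\pi$ eigenvalues, and they are simple. A normalized eigenvector $\psi$ lies in $\calD$ and satisfies
\[
|\ip\psi v|^2=2\pi,\qquad\|\psi\|_{H^m}\le C_m.
\]
Here $C_m$ depends only on $m$, $u_0$, and upper bounds for $T$ and the Sobolev norms of $W$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:newton}(2), $|u(t)|^2dx$ converges weakly to the spectral measure of $X$ in the state $v$. If this measure had no atom, the distribution functions would converge uniformly to a uniformly continuous function. This contradicts Proposition~\ref{prop:cauchy}(1), so an eigenvalue exists.

Let $\psi$ be a normalized eigenvector. By \eqref{eq:weyl}, $e^{-i\tau X}Pe^{i\tau X}=P+\tau K_\tau$, where $K_\tau\to K_0=I-\frac1{2\pi}vv^*$ in norm as $\tau\to0$. Therefore
\[
e^{-i\tau X}e^{i\xi P}e^{i\tau X}-e^{i\xi P}=i\tau\int_0^\xi e^{i\zeta(P+\tau K_\tau)}K_\tau e^{i(\xi-\zeta)P}d\zeta.
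\]
The left-hand side has zero expectation in the state $\psi$. Dividing by $\tau$ and letting $\tau\to0$, we get
\[
\ip{e^{i\xi P}\psi}\psi=\frac1{2\pi}\int_0^1\ip\psi{e^{-i(1-\sigma)\xi P}v}\ip{e^{i\sigma\xi P}v}\psi\,d\sigma.
\]
At $\xi=0$, this says $|\ip\psi v|^2=2\pi$. So no eigenvector is orthogonal to $v$, which gives simplicity, and Bessel's inequality bounds the number of eigenvalues. The right-hand side is smooth in $\xi$, with derivatives controlled by the norms $\|P^jv\|$. Hence the spectral measure of $P$ in the state $\psi$ has bounded moments of all orders. We conclude by Lemma~\ref{lem:newton}(2) and (3).
\end{proof}

\subsection{A generalized eigenfunction at the blow-up point}
Point evaluation at $x_0$ is not bounded by $\|f\|_{1,u}$ uniformly as $u$ concentrates. We correct it by a normalized Cauchy transform, of the kind used in the theory of rank-one perturbations \cite{Clark}.

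For $u\in H^\infty$, let
\[
g=\Pi(|u|^2),\qquad\alpha=(\tfrac12+g)^{-1},\qquad w=\alpha u,\qquad\theta=\alpha-1.
\]
Since $g+\ol g=|u|^2$, the holomorphic extension of $g$ to the upper half-plane has nonnegative real part. Thus $\alpha$ extends to a bounded holomorphic function there. On $\R$, we have $|w|^2+|\theta|^2=1$ and $\alpha g=\frac12(1-\theta)$. For $f\in H^1$, define
\[
\Phi_uf=(F,G),\qquad G=\alpha\Pi(\ol uf),\qquad F=f-uG.
\]

\begin{lem}[Desingularization]\label{lem:Phi}
We have $\|\Phi_uf\|=\|f\|$ and $\|\Phi_uf\|_{H^1}\sim\|f\|_{1,u}$, with constants that depend only on $\|L_uu\|$. Moreover, for $f\in\calD$ and $\chi\in C_c^\infty$,
\begin{gather}
\Phi_uu=\tfrac12(w,1-\theta),\qquad\Phi_u(xf)=x\Phi_uf+\tfrac i{2\pi}\ip fu(w,-\alpha),\label{eq:Phi x}\\
\Phi_u\big(\chi-u\Pi(\ol w\chi)\big)=\big(\chi-w\Pi(\ol w\chi),\ \theta\,\Pi(\ol w\chi)\big).\label{eq:Phi chi}
\end{gather}
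\end{lem}
\begin{proof}
Let $\Phi_uf_1=(F_1,G_1)$. From $(\frac12+g)G=\Pi(\ol uf)$ and $|u|^2=g+\ol g$, we compute
\[
\ol F_1F+\ol G_1G=\ol f_1f-G\,\Pi(\ol f_1u)-\ol G_1(1-\Pi)(\ol uf).
\]
The second term on the right is a product of two $L^2$ functions with positive frequencies, and the third is a product of two with negative frequencies. Both have integral zero, so $\Phi_u$ is an isometry. Applying $\Pi$, we also get
\[
r:=\Pi(\ol F_1F+\ol G_1G)=\Pi(\ol f_1f)-G\,\Pi(\ol f_1u).
\]

Now take $f_1=L_uu$, and put $q=\Pi(\ol uf)$. Using $Df=L_uf+uq$, $Du=f_1+ug$, and $\Pi(\ol g\,\ol uf)=\Pi(\ol gq)$, we find
\[
Dq=\Pi(\ol uL_uf)-\Pi(\ol f_1f)+gq.
\]
For $f=u$, this is a formula for $Dg$. Insert both formulas into $DG=\alpha(Dq-G\,Dg)$, and then into $DF=Df-G\,Du-u\,DG$. The result is
\[
D\Phi_uf-\Phi_uL_uf=G\cdot\big(\tfrac14w-F_1,\ \tfrac14(1-\theta)-G_1\big)+r\cdot(w,-\alpha).
\]
Since $w,\theta,\alpha$ are bounded by $2$, the right-hand side has $L^2$ norm at most
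\[
C\|f\|+C\|L_uu\|\|\Phi_uf\|_{L^\infty}\lesssim\|f\|+\|L_uu\|\|f\|^{\frac12}\|D\Phi_uf\|^{\frac12}.
\]
This proves the equivalence of norms.

The identities \eqref{eq:Phi x} follow from the definitions and $[x,\Pi]=\frac i{2\pi}\int$. For \eqref{eq:Phi chi}, let $f=\chi-u\Pi(\ol w\chi)$. Then
\[
\Pi(\ol uf)=\Pi\big((\ol u-\ol g\,\ol w)\chi\big)-g\Pi(\ol w\chi)=(\tfrac12-g)\Pi(\ol w\chi),
\]
and $\alpha(\frac12-g)=\theta$.
\end{proof}

\begin{lem}\label{lem:ell}
Let $X\psi=x_0\psi$ with $\|\psi\|=1$. There is a nonzero bounded complex-linear functional $\ell$ on $H^1$ such that $\ell(v)=\ell(\psi)=0$ and
\begin{equation}\label{eq:ell}
\ell((X-x_0)\varphi)=0\quad(\varphi\in\calD),\qquad\ell(e^{i\tau X}\varphi)=e^{i\tau x_0}\ell(\varphi)\quad(\varphi\in H^1).
\end{equation}
\end{lem}
\begin{proof}
Take $t_n\uparrow T$, and let $u_n=u(t_n)$, with associated functions $w_n,\theta_n$. Let $\ell_n(\varphi)$ be the value at $x_0$ of the first component of $\Phi_{u_n}U(t_n)\varphi$. By Lemmas~\ref{lem:hierarchy} and \ref{lem:Phi}, $w_n$ and $1-\theta_n$ are bounded in $H^1$, and
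\begin{equation}\label{eq:elln}
|\ell_n(\varphi)|\lesssim\|\varphi\|^{\frac12}\|\varphi\|_{H^1}^{\frac12}.
\end{equation}
Along a subsequence, $\ell_n$ converges weakly-$*$ to some $\ell$. By \eqref{eq:Phi x}, $\ell_n(v)=\frac12w_n(x_0)$ and $\ell_n((X(t_n)-x_0)\varphi)=\frac i{2\pi}\ip\varphi vw_n(x_0)$ for $\varphi\in\calD$. In the limit,
\[
\ell((X-x_0)\varphi)=\tfrac i\pi\ip\varphi v\,\ell(v).
\]
Taking $\varphi=\psi$ gives $\ell(v)=0$. Hence $w_n(x_0)\to0$ and \eqref{eq:ell} holds, the second part by integration in $\tau$ and density. Next, apply \eqref{eq:weyl} to $\psi$ and evaluate $\ell$. Since $\ell(v_\sigma)=0$, we obtain $\tau\ell(\psi)=0$.

It remains to show that $\ell\ne0$. Fix $\chi\in C_c^\infty$ with $\chi(x_0)=1$, and set
\[
f_n=\chi-u_n\Pi(\ol w_n\chi),\qquad\varphi_n=U(t_n)^*f_n.
\]
By \eqref{eq:Phi chi}, $\varphi_n$ is bounded in $H^1$ and $\ell_n(\varphi_n)\to1$. Moreover,
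\[
xf_n=\big(x\chi-u_n\Pi(\ol w_nx\chi)\big)-\tfrac i{2\pi}u_n\textstyle\int\ol w_n\chi
\]
is bounded in $L^2$, again by \eqref{eq:Phi chi}. So $X(t_n)\varphi_n$ is bounded in $L^2$, and by Lemma~\ref{lem:newton}(1) so is $x\varphi_n$. A subsequence of $\varphi_n$ therefore converges in $L^2$ to some $\varphi\in H^1$. By \eqref{eq:elln}, $\ell(\varphi)=1$.
\end{proof}

\subsection{Linearized dynamics}
Let $\calB=\mathcal L(H^3,H^1)$. A \emph{Jacobi field} is a strongly continuous pair $(A,B):[0,T]\to\calB^2$ that solves
\begin{equation}\label{eq:jacobi}
\dot A=2B,\qquad\dot B=-dW'(X(t))[A].
\end{equation}
The coefficients are bounded on all of $[0,T]$. By Picard iteration, any data in $\calB^2$ at any time $s\in[0,T]$ determine a unique Jacobi field, whose norm is bounded by a constant times that of the data.

\begin{lem}[Gauge directions]\label{lem:gauge}
Let $S$ be bounded from $H^{m+1}$ to $H^m$ for all $m$, with $S\calD\subset\calD$. Suppose that $i[S,X(s)]$ extends from $\calD$ to an element of $\calB$ for some $s\in[0,T]$. Then $(i[S,X(t)],i[S,P(t)])$ is a Jacobi field.
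\end{lem}
\begin{proof}
By Lemma~\ref{lem:newton}(1), $A(t)=i[S,X(t)]$ lies in $\calB$ and $\dot A=2i[S,P(t)]$. Differentiating $e^{i\sigma X(t)}Se^{i(\tau-\sigma)X(t)}$ in $\sigma$ on $\calD$ gives $i[S,a(X(t))]=da(X(t))[A(t)]$. With $a=W'$, this is the second equation in \eqref{eq:jacobi}.
\end{proof}

\begin{lem}[Cyclicity]\label{lem:cyclic}
The vectors $R(k)v_\tau$, with $k\in\C\setminus\R$ and $\tau\in\R$, span a dense subspace of $H^1$.
\end{lem}
\begin{proof}
Let $\mathcal K$ be their closed span in $L^2$. It is invariant under the resolvents of $P$, and it contains each $v_\tau$. From \eqref{eq:weyl},
\begin{equation}\label{eq:weyl res}
e^{i\tau X}R(k-\tau)f=R(k)\Big(e^{i\tau X}f-\frac1{2\pi}\int_0^\tau\ip{R(k-\tau)f}{v_{\sigma-\tau}}v_\sigma\,d\sigma\Big).
\end{equation}
So $\mathcal K$ is also invariant under $e^{i\tau X}$. The orthogonal projection $E$ onto $\mathcal K$ therefore commutes with $P$ and $X$. By Lemma~\ref{lem:newton}, it is bounded on each $H^m$ and preserves $\calD$.

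The Jacobi field of Lemma~\ref{lem:gauge} with $S=E$ vanishes at time $T$, hence also at time $0$. Thus $E$ commutes with $x$, so it is multiplication by an indicator function. As $E$ preserves $H^1$ and $Ev=v\ne0$, we have $E=I$. Finally, $P-i:H^1\to L^2$ is an isomorphism. The image of our span contains $v_\tau$ and $(P-i)R(k)v_\tau=v_\tau+(k-i)R(k)v_\tau$, so it is dense in $\mathcal K=L^2$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Variation of the lifespan}
Fix $u_0\in H^\infty$ and $V$ satisfying \eqref{eq:V}. Let $\Omega=\{\omega\in C([0,\infty)):\omega(0)=0\}$, with the topology of locally uniform convergence. Let $T(\omega)\in(0,\infty]$ be the lifespan for $W=V(x+\omega(t))$. By Proposition~\ref{prop:cauchy}(2), $T$ is lower semicontinuous, hence Borel. We call $\omega$ \emph{rough} if it is not Lipschitz on any interval.

Suppose that $T=T(\omega)<\infty$. For real $h\in C_c^\infty((0,\infty))$, let $A_h:[0,T]\to\mathcal L(H^1,H^1)$ solve
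\begin{equation}\label{eq:Ah}
\ddot A_h=-2\,dW'(X(t))[A_h]-2h(t)V''(X(t)+\omega(t)),\qquad A_h(0)=\dot A_h(0)=0.
\end{equation}
For each eigenvalue of $X(T)$, fix $\psi$ and $\ell$ as in Lemma~\ref{lem:ell}, and put
\[
Z(h)=\ell(A_h(T)\psi)\in\C.
\]
The map $Z$ is real-linear, and it is continuous for the uniform norm. The proof of the next proposition is postponed to Section~\ref{sec:transversal}.

\begin{prop}[Transversality]\label{prop:transversal}
If $\omega$ is rough and $T(\omega)<\infty$, then $Z$ is onto $\C$ for each eigenvalue of $X(T)$.
\end{prop}

Fix a countable $\mathbb Q$-linear subspace $\calQ$ of the real functions in $C_c^\infty((0,\infty))$ that is dense for the uniform norm. For $h=(h_1,h_2)\in\calQ^2$ and $p\in\R^2$, write $p\cdot h=p_1h_1+p_2h_2$.

\begin{lem}\label{lem:lifespan}
If $\omega$ is rough and $T(\omega)<\infty$, there are $h\in\calQ^2$ and $N\in\mathbb N$ such that
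\begin{equation}\label{eq:lifespan}
|T(\omega+p\cdot h)-T(\omega)|\ge|p|/N\qquad\text{for }|p|\le1/N.
\end{equation}
\end{lem}
\begin{proof}[Proof assuming Proposition \ref{prop:transversal}]
There are finitely many eigenvalues. For each of them, the form $\Im(\ol{Z(h_1)}Z(h_2))$ does not vanish identically on $\calQ^2$. On a suitable finite-dimensional subspace, the product of these forms is a nonzero polynomial. We can thus choose $h\in\calQ^2$ such that, for every eigenvalue,
\begin{equation}\label{eq:rank}
Z(p\cdot h)\ne0\qquad\text{for all }p\in\R^2\setminus\{0\}.
\end{equation}

Suppose that \eqref{eq:lifespan} fails for every $N$. Then there are $0\ne p_n\to0$ such that $T_n=T(\omega+p_n\cdot h)$ satisfies $|T_n-T|=o(|p_n|)$. We may assume $p_n/|p_n|\to p_*$. Let $W_n$ and $X_n(t)$ correspond to the path $\omega+p_n\cdot h$. The $W_n$ have the same Sobolev norms as $V$, so the constants below do not depend on $n$.

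\textbf{Step 1.} We expand $X_n$. On $[0,\min(T,T_n)]$, \eqref{eq:stability} gives $X_n(t)-X(t)=O(|p_n|)$ in $\mathcal L(H^1,H^1)$. By \eqref{eq:taylor},
\[
W_n'(X_n)-W'(X)=dW'(X)[X_n-X]+(p_n\cdot h)V''(X+\omega)+O(|p_n|^2)
\]
in the same norm. Comparing \eqref{eq:difference} with \eqref{eq:Ah} and using Gronwall's inequality, we get $X_n(t)-X(t)=A_{p_n\cdot h}(t)+O(|p_n|^2)$. By Lemma~\ref{lem:newton}(1), a change of time by $o(|p_n|)$ costs $o(|p_n|)$ in $\mathcal L(H^2,H^1)$. Hence
\begin{equation}\label{eq:expansion}
\Delta_n:=X_n(T_n)-X(T)=|p_n|\big(A_{p_*\cdot h}(T)+o(1)\big)\quad\text{in }\mathcal L(H^2,H^1).
\end{equation}

\textbf{Step 2.} We pass to the limit in the eigenvalue equation. By Lemma~\ref{lem:eigen}, there are $x_n\in\R$ and normalized $\psi_n\in\calD$, bounded in every $H^m$, such that
\begin{equation}\label{eq:eigen n}
(X(T)-x_n)\psi_n=-\Delta_n\psi_n,\qquad|\ip{\psi_n}v|^2=2\pi.
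\end{equation}
The $x_n$ are bounded. Otherwise, the first relation would force a subsequence of $\psi_n$ to converge weakly to zero, against the second. Along a subsequence, $x_n\to x_0$ and $\psi_n\rightharpoonup\psi$ in $H^2$. Then $X(T)\psi=x_0\psi$ and $|\ip\psi v|^2=2\pi$. By Lemma~\ref{lem:eigen}, $\psi$ is the normalized eigenvector for $x_0$, up to a phase that does not affect \eqref{eq:rank}.

Pairing \eqref{eq:eigen n} with $\psi$ gives $(x_n-x_0)\ip{\psi_n}\psi=\ip{\Delta_n\psi_n}\psi$, so $x_n-x_0=O(|p_n|)$. Applying $\ell$ to \eqref{eq:eigen n}, and using $\ell(\psi_n)\to\ell(\psi)=0$, we find
\[
\ell(\Delta_n\psi_n)=(x_n-x_0)\ell(\psi_n)=o(|p_n|).
\]
By \eqref{eq:expansion}, this yields $Z(p_*\cdot h)=0$, which contradicts \eqref{eq:rank}.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:blowup}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $h\in\calQ^2$ and $N\in\mathbb N$, let $\calS_{h,N}$ be the set of $\omega\in\Omega$ such that $T(\omega)<\infty$ and \eqref{eq:lifespan} holds for almost every $|p|\le1/N$. It is Borel by Tonelli's theorem. The path $\kappa\beta$ is almost surely rough. By Lemma~\ref{lem:lifespan}, it suffices to show that $\mathbb P(\kappa\beta\in\calS_{h,N})=0$ for each of the countably many pairs $(h,N)$.

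Fix any $\omega\in\Omega$. We claim that $\mathcal E=\{p\in\R^2:\omega+p\cdot h\in\calS_{h,N}\}$ has Lebesgue measure zero. It is a countable union of Borel sets $\mathcal E'$ of diameter at most $1/N$, on each of which $T(\omega+p\cdot h)$ takes values in an interval of length one. Divide that interval into $n$ equal parts. This divides $\mathcal E'$ into $n$ pieces. If $p_0$ belongs to a piece, then almost every point of that piece lies within distance $N/n$ of $p_0$, because $\omega+p_0\cdot h\in\calS_{h,N}$. Hence $|\mathcal E'|\le n\cdot\pi(N/n)^2$. Letting $n\to\infty$ proves the claim.

By Fubini's theorem, $\mathbb P(\kappa\beta+p\cdot h\in\calS_{h,N})=0$ for almost every $p$. By the Cameron--Martin theorem, the laws of $\kappa\beta+p\cdot h$ and $\kappa\beta$ are equivalent. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
By \cite[Theorem 1.1]{JK} and scaling, (CM-DNLS) has an $H^\infty$ solution $u^0$ that blows up at time $1$, with mass $M<2\pi+\eps$. Let $V_\mu(x)=\mu^2V(\mu x)$. By scaling again, it suffices to find a blow-up solution of mass $M$ with $W=V_\mu$, for some $\mu>0$.

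The direction of time does not matter. Indeed, as in \cite{KKK,JK}, the function $q=u\exp(-\frac i2\int_{-\infty}^x|u|^2)$ solves
\[
i\partial_tq+\partial_{xx}q+|D|(|q|^2)q-\tfrac14|q|^4q=V_\mu q,
\]
since the potential does not enter the equation for $|u|^2$. The gauge map is a bijection of $H^\infty$, and this equation is invariant under $q(t)\mapsto\ol{q(-t)}$. So suppose, for contradiction, that all $H^\infty$ solutions of mass $M$ with $W=V_\mu$ are global in both directions.

Take $t_n\uparrow1$, and let $u^n$ be the solution with $W=V_\mu$ and $u^n(t_n)=u^0(t_n)$. The quantities $\|u^0\|_{m,u^0}$ are conserved. By Lemma~\ref{lem:hierarchy}(2), applied backward from $t_n$, the norms $\|u^n\|_{m,u^n}$ are bounded on $[0,t_n]$ uniformly in $n$. Use \eqref{eq:difference} with initial time $t_n$, $W_1=V_\mu$, and $W_2=0$. At time $0$, the two position operators then differ by at most $\|V_\mu'\|_{L^\infty}=\mu^3\|V'\|_{L^\infty}$ in the operator norm of $L^2$. By \eqref{eq:duhamel},
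\[
\Big|\int a\,\big(|u^n(0)|^2-|u^0(0)|^2\big)dx\Big|\le\mu^3M\|V'\|_{L^\infty}\int|\tau\widehat a(\tau)|\,d\tau.
\]
Choose $\delta$ with $\fm_\delta(u^0(0))\le\eps_0/6$, and let $a$ run over the translates of a bump function at scale $\delta$. For a sufficiently small $\mu$, independent of $n$, we get $\fm_\delta(u^n(0))\le\eps_0$. Thus $u^n(0)$ is bounded in $H^\infty$.

Applying \eqref{eq:cont} to both solutions on $[0,t_n]$, we also obtain
\[
\int_{|x|>2R}|u^n(0)|^2dx\le\int_{|x|>R}|u^0(0)|^2dx+\frac CR.
\]
So a subsequence of $u^n(0)$ converges in $H^\infty$ to a datum of mass $M$. Its solution is global by assumption. By Proposition~\ref{prop:cauchy}(2), $u^n(t_n)=u^0(t_n)$ is then bounded in $H^1$ along the subsequence. This contradicts the blow-up of $u^0$.
\end{proof}

\section{Transversality}\label{sec:transversal}

We now prove Proposition~\ref{prop:transversal}. Suppose that $Z$ is not onto. After multiplying $\ell$ by a nonzero complex number, we may assume that
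\begin{equation}\label{eq:assume}
\Re\ell(A_h(T)\psi)=0\qquad\text{for all real }h\in C_c^\infty((0,\infty)).
\end{equation}
We will deduce that $\ell=0$, which contradicts Lemma~\ref{lem:ell}.

\subsection{The adjoint solution}
For $s\in[0,T]$ and $A_0,B_0\in\calB$, let $(A,B)$ be the Jacobi field with data $(A_0,B_0)$ at time $s$, and set
\[
\Lambda_s(A_0,B_0)=\Re\ell(A(T)\psi).
\]
The functionals $\Lambda_s$ are uniformly bounded, and
\begin{equation}\label{eq:Lambda end}
\Lambda_s(A_0,B_0)=\Re\ell(A_0\psi)+O\big((T-s)(\|A_0\|_{\calB}+\|B_0\|_{\calB})\big).
\end{equation}
By the Picard series, $\Lambda_s(A_s,B_s)$ is continuous in $s$ for a strongly continuous pair $(A_s,B_s)$. For a strongly $C^1$ pair, Duhamel's formula gives
\begin{equation}\label{eq:Lambda derivative}
\frac d{ds}\Lambda_s(A_s,B_s)=\Lambda_s\big(\dot A_s-2B_s,\ \dot B_s+dW'(X(s))[A_s]\big).
\end{equation}

For $s<T$, it is convenient to return to the physical variables. We write
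\[
\tilde\Lambda_s(A_0,B_0)=\Lambda_s\big(U(s)^*A_0U(s),U(s)^*B_0U(s)\big),\qquad u=u(s).
\]
Let $S$ be bounded from $H^{m+1}$ to $H^m$ for all $m$, with $S\calD\subset\calD$ and $[S,x]\in\calB$. Put $\tilde S=U(s)^*SU(s)$. By Lemma~\ref{lem:gauge} and \eqref{eq:ell},
\begin{equation}\label{eq:gauge}
\tilde\Lambda_s\big(i[S,x],i[S,L_u]\big)=\Re\ell\big(-i(X(T)-x_0)\tilde S\psi\big)=0.
\end{equation}
Finally, define
\[
Y_s(\eta)=\tilde\Lambda_s(0,dL_u[\eta]).
\]
This is a real-linear functional on $H^1$, bounded locally uniformly in $s\in[0,T)$. We write it as $Y_s(\eta)=\Re\ip\eta{y(s)}$ with $y(s)\in H^{-1}$.

\begin{lem}\label{lem:adjoint}
If $\eta$ is $C^1$ in $s$ with values in $H^\infty$, then
\begin{equation}\label{eq:adjoint}
\frac d{ds}Y_s(\eta)=Y_s\big(\dot\eta-d\calF_u[\eta]\big).
\end{equation}
If $f$ is a real function of $x$, bounded with all its derivatives, then $\mu_s(f):=Y_s(ifu)$ satisfies
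\begin{equation}\label{eq:mu}
\mu_s(f)=\Lambda_s\big(0,f'(X(s))\big),\qquad\frac d{ds}\mu_s(f)=Y_s(2f'u'+f''u).
\end{equation}
\end{lem}
\begin{proof}
Let $S=dH_u[\eta]$. By \eqref{eq:x}, $i[S,x]=2dL_u[\eta]$. Differentiating \eqref{eq:lax} with respect to $u$ in the direction $\eta$, we get
\[
\partial_s\big(dL_u[\eta]\big)+i\big[H_u+W,dL_u[\eta]\big]=dL_u\big[\dot\eta-d\calF_u[\eta]\big]-i[S,L_u].
\]
Therefore, \eqref{eq:Lambda derivative} gives
\[
\frac d{ds}Y_s(\eta)=Y_s\big(\dot\eta-d\calF_u[\eta]\big)-\tilde\Lambda_s\big(i[S,x],i[S,L_u]\big).
\]
The last term vanishes by \eqref{eq:gauge}, which proves \eqref{eq:adjoint}.

The first part of \eqref{eq:mu} follows from \eqref{eq:phase} and \eqref{eq:gauge} with $S=f$. For the second part, note that
\begin{equation}\label{eq:dF}
d\calF_u[\eta]=i\eta''+i\big(2D_+(|u|^2)-W\big)\eta+u\,(i|D|+\partial_x)\big(2\Re(\ol u\eta)\big).
\end{equation}
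For $\eta=ifu$, the last term is zero, and $\dot\eta-d\calF_u[\eta]=2f'u'+f''u$.
\end{proof}

\subsection{Roughness and unique continuation}

\begin{lem}\label{lem:rough}
For $0<s<T$, the distribution $\ol uy$ is real. Equivalently, $\mu_s=0$.
\end{lem}
\begin{proof}
Put $J_k(s)=\mu_s(V^{(k)}(\cdot+\omega(s)))$. These are continuous functions on $[0,T)$. By \eqref{eq:Ah}, \eqref{eq:Lambda derivative}, and \eqref{eq:mu},
\[
\Re\ell(A_h(T)\psi)=-\int_0^Th(s)J_1(s)\,ds.
\]
So \eqref{eq:assume} gives $J_1\equiv0$.

Suppose that $J_k\equiv0$. By \eqref{eq:mu}, $s\mapsto\mu_s$ is locally bounded in $H^{-1}$ and locally Lipschitz in $H^{-3}$. Hence, for $s,s'$ in a compact subinterval of $(0,T)$,
\[
0=J_k(s')-J_k(s)=\big(\omega(s')-\omega(s)\big)\big(J_{k+1}(s)+O(|\omega(s')-\omega(s)|)\big)+O(|s'-s|).
\]
If $J_{k+1}$ were nonzero at some point, $\omega$ would be Lipschitz near that point. As $\omega$ is rough, $J_{k+1}\equiv0$. Thus all the $J_k$ with $k\ge1$ vanish.

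Fix $s$. By \eqref{eq:V}, the function
\[
z\mapsto\mu_s(V'(\cdot+z))=\frac1{2\pi}\int e^{iz\xi}\,i\xi\widehat V(\xi)\,\ol{\widehat{\mu_s}(\xi)}\,d\xi
\]
is analytic in a strip around $\R$. Its derivatives at $z=\omega(s)$ are the numbers $J_k(s)$, so it vanishes identically. Since $\widehat V\ne0$ almost everywhere, $\widehat{\mu_s}=0$.
\end{proof}

We need a unique continuation statement of the type proved in \cite{SS}. We include a proof because our solutions are only distributions.

\begin{lem}\label{lem:UC}
Let $J$ and $I$ be nonempty open intervals. Let $r\in L^\infty_{\rm loc}(J;H^{-1})$ solve $\dot r=ir''+c_1r'+c_0r$ on $J\times\R$, where $c_0$, $c_1$, and all their $x$-derivatives are continuous. If $r=0$ on $J\times I$, then $r=0$.
\end{lem}
\begin{proof}
By translation and reflection, we may assume $0\in I$ and consider only $x>0$. Let $q$ be the third primitive in $x$ of $\mathbf 1_{x>0}r$ that vanishes for $x\le0$. Then $q\in L^\infty_{\rm loc}(J;H^2_{\rm loc})$. Put $\mathcal P=i\partial_t+\partial_{xx}$. Integrating the equation three times, and integrating by parts, we obtain on compact sets
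\[
|\mathcal Pq|\lesssim|q'|+|q|+\int_0^x|q|.
\]

Fix $t_0\in J$ and $x_1>0$. Let $\Psi=\frac12(x_1+1-x)^2-C_0(t-t_0)^2$, with $C_0$ so large that $\mathcal O=\{0\le x\le x_1,\ \Psi\ge\frac12\}$ is a compact subset of $J\times\R$. The symmetric and antisymmetric parts of $e^{\lambda\Psi}\mathcal Pe^{-\lambda\Psi}$ are
\[
i\partial_t+\partial_{xx}+\lambda^2(\Psi')^2\qquad\text{and}\qquad-\lambda(2\Psi'\partial_x+1+i\dot\Psi).
\]
Their commutator is $-4\lambda\partial_{xx}+4\lambda^3(\Psi')^2-2C_0\lambda$, and $|\Psi'|\ge1$ on $\mathcal O$. So, for large $\lambda$ and $f$ supported in $\mathcal O$, we have in $L^2_{t,x}$
\[
\lambda^{\frac12}\|e^{\lambda\Psi}f'\|+\lambda^{\frac32}\|e^{\lambda\Psi}f\|\lesssim\|e^{\lambda\Psi}\mathcal Pf\|.
\]
By mollification, this applies to $f=\mathbf 1_{x\le x_1}\zeta(\Psi)q$. Here $\zeta$ is smooth and nondecreasing, with $\zeta=0$ below $\frac12+\eps$ and $\zeta=1$ above $\frac12+2\eps$. On $\mathcal O$, the weight $\Psi$ decreases in $x$, so
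\[
e^{\lambda\Psi}|\mathcal Pf|\lesssim e^{\lambda\Psi}(|f'|+|f|)+\int_0^xe^{\lambda\Psi}|f|+e^{\lambda(\frac12+2\eps)}(|q'|+|q|).
\]
The terms containing $f$ are absorbed for large $\lambda$. Letting $\lambda\to\infty$ and then $\eps\to0$, we find that $q=0$ near $\{t_0\}\times[0,x_1)$. Since $t_0$ and $x_1$ are arbitrary, $q=0$.
\end{proof}

\begin{lem}\label{lem:mass}
For $0<s<T$, $y(s)$ is a real multiple of $u(s)$. In particular, $Y_s(\eta)=0$ whenever $\Re\ip\eta{u(s)}=0$.
\end{lem}
\begin{proof}
Take $\eta$ independent of $s$ in \eqref{eq:adjoint}, and use \eqref{eq:dF}. The nonlocal term with $|D|$ has the form $ifu$ with $f$ real, so it drops out by Lemma~\ref{lem:rough}. Since $\ol uy$ is real, we are left with
\begin{equation}\label{eq:y}
\dot y=iy''+2u(\ol uy)'+i\big(2\ol{D_+(|u|^2)}-W\big)y.
\end{equation}
This is a local, complex-linear equation for $y$. It is also solved by $u$, because $2iD_+(|u|^2)=2i\ol{D_+(|u|^2)}+2(|u|^2)'$.

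Fix $s_0\in(0,T)$. Choose a rectangle $J\times I$, with $s_0\in J$, on which $u\ne0$. There, $y=\phi u$ for a real distribution $\phi$. By Lemma~\ref{lem:rough} and \eqref{eq:mu}, we have $Y_s(2f'u'+f''u)=0$ for all real $f$ with $f'\in C_c^\infty(I)$. This says that $\phi$ annihilates $(|u|^2f')'$, so $\phi'=0$. Inserting $y=\phi(s)u$ into \eqref{eq:y} shows that $\phi$ is a constant on $J\times I$. Lemma~\ref{lem:UC}, applied to $y-\phi u$, gives $y=\phi u$ on $J\times\R$. As $y$ is weakly continuous in $s$, this holds at $s_0$.
\end{proof}

\subsection{Variations that stay regular at the blow-up time}

\begin{proof}[Proof of Proposition \ref{prop:transversal}]
Fix $k\in\C\setminus\R$, $\tau\in\R$, and $c\in\C$.

\textbf{Step 1.} We construct a variation that preserves the mass. At a time $s\in(0,T)$, let
\[
\gamma=ce^{i\tau x},\qquad a=(L_u-k)^{-1}(\gamma u),\qquad b=(L_u-\ol k)^{-1}u,\qquad S=\Gamma(a,b)+\Gamma(b,a).
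\]
We have $\Gamma(L_ua,b)-\Gamma(a,L_ub)=\Gamma(\gamma u,b)-\Gamma(a,u)$. So \eqref{eq:LGamma} gives
\[
[L_u,\Gamma(a,b)]=K+\Gamma(\eta_1,u)+\Gamma(u,\eta_2),
\]
where
\[
K=[\gamma,\Gamma(u,b)],\qquad\eta_1=a\big(\Pi(\ol bu)-1\big),\qquad\eta_2=b\big(\ol\gamma-\Pi(\ol au)\big).
\]
Put $\eta=i(\eta_1-\eta_2)$. Taking adjoints and using \eqref{eq:x}, we obtain
\begin{equation}\label{eq:S}
i[S,x]=\tfrac1{2\pi}(ab^*+ba^*),\qquad i[S,L_u]=dL_u[\eta]-iK+iK^*.
\end{equation}
Since $\ip{\gamma u}b=\ip{(L_u-k)a}b=\ip au$, the number
\[
\ip{\eta_1-\eta_2}u=2\Re\ip{\Pi(\ol bu)}{\ol au}-2\Re\ip au
\]
is real. Hence $\Re\ip\eta u=0$, and $Y_s(\eta)=0$ by Lemma~\ref{lem:mass}. Combining this with \eqref{eq:gauge} and \eqref{eq:S}, we get
\begin{equation}\label{eq:test}
\tilde\Lambda_s\big(\tfrac1{2\pi}(ab^*+ba^*),\ -iK+iK^*\big)=0.
\end{equation}

\textbf{Step 2.} We let $s\uparrow T$. From now on, $X$, $P$, $R(k)$, and $v_\tau$ refer to time $T$. By Lemma~\ref{lem:newton},
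\[
U(s)^*a\to cR(k)v_\tau,\qquad U(s)^*b\to b_*:=R(\ol k)v\qquad\text{in }H^\infty.
\]
By \eqref{eq:exp}, $U(s)^*KU(s)$ is an integral, over $\sigma$ between $0$ and $\tau$, of rank-one operators built from $e^{i\sigma X(s)}v$ and $e^{i(\sigma-\tau)X(s)}U(s)^*b$. Thus it stays bounded in $\calB$, and so does its adjoint. Now \eqref{eq:Lambda end} and \eqref{eq:test} give
\[
\Re\Big[c\,\ip\psi{b_*}\,\ell(R(k)v_\tau)+\ol c\,\ell(b_*)\ip\psi{R(k)v_\tau}\Big]=0.
\]
Since $c$ and $\tau$ are arbitrary, the functional
\[
\ell_k(\varphi)=\ip\psi{b_*}\,\ell(\varphi)+\ol{\ell(b_*)}\,\ip\varphi\psi
\]
satisfies
\begin{equation}\label{eq:ellk}
\ell_k(R(k)v_\tau)=0\qquad\text{for all }\tau\in\R.
\end{equation}

\textbf{Step 3.} We conclude. By \eqref{eq:ell}, $\ell_k(e^{i\tau X}\varphi)=e^{i\tau x_0}\ell_k(\varphi)$. Apply $\ell_k$ to \eqref{eq:weyl res} with $f=v$. By \eqref{eq:ellk}, this gives $\ell_k(R(k-\tau)v)=0$ for all real $\tau$. As $\tau\to\infty$, we have $\tau R(k-\tau)v\to v$ in $H^1$, so $\ell_k(v)=0$. Since $\ell(v)=0$ and $\ip v\psi\ne0$, it follows that $\ell(b_*)=0$. Thus \eqref{eq:ellk} reduces to
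\[
\ip{R(k)\psi}v\,\ell(R(k)v_\tau)=0\qquad\text{for all }k\in\C\setminus\R,\ \tau\in\R.
\]
Both factors are holomorphic in $k$. The first is not identically zero in either half-plane, because $-k\ip{R(k)\psi}v\to\ip\psi v\ne0$ as $k\to\pm i\infty$. Therefore $\ell(R(k)v_\tau)=0$ for all $k$ and $\tau$. By Lemma~\ref{lem:cyclic}, $\ell=0$, which contradicts Lemma~\ref{lem:ell}.
\end{proof}

\end{document}
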